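\documentclass[twoside,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\def\hE{\mathbb{E}}\def\hP{\mathbb{P}}\def\hR{\mathbb{R}}
\def\hF{\mathbb{F}}\def\hG{\mathbb{G}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cA{\mathcal{A}}\def\cW{\mathcal{W}}
\def\ba{\boldsymbol{\alpha}}
\def\1{{\bf 1}}
\def\qed{\hfill\rule{.25cm}{.25cm}\medskip}

\begin{document}
\title{\bf On Uniqueness in Law for It\^o Equations with Measurable Coefficients under Fractional Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we study It\^o equations in $\hR^d$ perturbed by an additive fractional Brownian motion with Hurst index $H$. Such a noise is known to compensate for an irregular drift, but for a merely measurable diffusion coefficient only existence results have been available. We prove existence and uniqueness in law for all bounded Borel coefficients, in every dimension, whenever $H<1/2$. No continuity and no ellipticity is assumed. More generally, it suffices that $|b|+|\sigma|^2$ belong to $L^p_tL^q_x$, locally uniformly in space, with $1/p+H(2+d/q)<1$. For $d\ge2$ we show that uniqueness can fail when this inequality is reversed, and that for every $H$ there are bounded coefficients with no strong solution. The proof freezes the fractional path, introduces an auxiliary equation with regular coefficients, and compares the two equations on short intervals by means of a Krylov estimate and an expansion of high order.
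\end{abstract}

\noindent{\bf Keywords.} Regularization by noise, fractional Brownian motion, measurable diffusion coefficient, uniqueness in law, Krylov estimate.

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 60H10, 60H50, 60G22, 60H07.

\section{Introduction}

In this paper we ask whether an additive noise can restore the well-posedness of a stochastic differential equation whose {\it diffusion} coefficient is irregular. To be specific, fix $T>0$ and $H\in(0,1)$, and consider
\begin{equation}\label{SDE}
X_t=x+\int_0^tb(r,X_r)dr+\int_0^t\sigma(r,X_r)dW_r+B^H_t,\qquad t\in[0,T],
\end{equation}
where $W$ is a Brownian motion in $\hR^{d'}$ and $B^H$ is an independent fractional Brownian motion in $\hR^d$. The coefficients are only Borel functions, and $\sigma$ may vanish. This is the situation, for instance, in a closed-loop system where a bang-bang feedback acts on the volatility.

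Without the last term the picture for bounded coefficients is classical. The law of the solution is unique if $\sigma\sigma^*$ is continuous and positive definite \cite{SV}, and neither hypothesis can be dropped. Girsanov \cite{Gi} found a continuous degenerate coefficient with many solutions, and Nadirashvili \cite{Na} found a uniformly elliptic Borel one in dimension $d\ge3$. If both hypotheses are dropped, there may be no solution at all: take $d=1$, $x=0$, $b=0$ and $\sigma=\1_{\{0\}}$.

With the last term, much is known when $\sigma\equiv0$. We mention \cite{NO,CG,GG,BLM} for strong well-posedness, \cite{BG} for weak existence with integrable drifts, \cite{BMy} for weak uniqueness with distributional drifts, and \cite{HR} for pathwise non-uniqueness. Galeati and Harang \cite{GH} regularized an irregular multiplicative coefficient when $W$ is replaced by a fractional Brownian motion of index larger than $1/2$, so that no quadratic variation is present. For the It\^o equation (\ref{SDE}), the closest work is that of Bechtold and Hofmanov\'a \cite{BH}. They freeze the path of $B^H$ and construct weak solutions for $\sigma$ in a Lebesgue space, provided $H$ lies below a threshold depending on the dimension and the integrability. Their argument is by compactness, and to our knowledge the question of uniqueness has remained open.

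There are two obstacles. First, the difference of two solutions is governed by $|\sigma(t,X_t)-\sigma(t,X'_t)|^2$. This quantity is nonnegative, so the oscillations of $B^H$ produce no cancellation in it. Second, the usual routes to uniqueness in law are closed. A martingale term cannot be removed by a change of measure, $B^H$ is not Markovian, and the equation with a frozen path is degenerate.

Our main result (Theorem \ref{main}) is that (\ref{SDE}) has a weak solution, unique in law, whenever $|b|+|\sigma|^2$ is in $L^p_tL^q_x$, locally uniformly in space, with $p,q\in(1,\infty]$ and
\begin{equation}\label{sub}
\frac1p+H\Big(2+\frac dq\Big)<1.
\end{equation}
In particular, {\it every} pair of bounded Borel coefficients is allowed, in every dimension, as soon as $H<1/2$. Condition (\ref{sub}) describes the whole range in which the coefficients are subcritical for the scaling of $B^H$. For $d\ge2$ the result is sharp in two respects. Uniqueness in law can fail when (\ref{sub}) is strictly reversed (Theorem \ref{super}), and strong solutions need not exist even for bounded coefficients (Theorem \ref{nostrong}).

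In freezing the input and using a Krylov estimate we follow the work of Bai and Ma \cite{BM} on optimal dividends in a renewal risk model. Their closed-loop equation also has a discontinuous coefficient and a non-Markovian additive input, namely the claim process. They enlarge the state to recover the Markov property, introduce a regular auxiliary problem, freeze and subtract the path of the input, and pass to the limit with a Krylov estimate. These four steps have analogues here, but two ingredients are different. The Krylov estimate of \cite{BM} rests on the ellipticity of the frozen equation, whereas ours comes from averaging over the input. The one-dimensional comparison theorem used there gives way to a telescoping sum of Lindeberg type. On an interval of length $\tau$, we show that the equation determines the law of any solution up to an error of order $\tau^{N\kappa}$, where $\kappa>0$ is fixed and $N$ is arbitrary. These errors simply add up, so the expansion never has to converge.

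The expansion is a truncated form of the perturbation series of \cite{SV}. Its terms are estimated by Gaussian integration by parts, as was done for drift terms in \cite{Da,BNP}. The use of a curve as the state of a fractional equation goes back at least to \cite{VZ}.

Section 2 fixes the setting, and Section 3 introduces the auxiliary equation. In Section 4 we prove the Krylov estimate and deduce existence. Section 5 contains the local expansion, from which uniqueness follows in Section 6. The two counterexamples are given in Section 7. One lemma on Gaussian processes is proved in the Appendix.

\section{Preliminaries}

By a {\it set-up} we mean a probability space $(\Omega,\cF,\hP)$ with a filtration $\hF=\{\cF_t\}$ satisfying the usual conditions, and an $\hF$-Brownian motion $(W,B)$ in $\hR^{d'}\times\hR^d$. The fractional Brownian motion is given by its canonical representation
$$B^H_t=\int_0^tK_H(t,r)dB_r.$$
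For each $t$, the families $\{B^H_r\}_{r\le t}$ and $\{B_r\}_{r\le t}$ span the same Gaussian space (cf. \cite{DU}).

For Borel functions $f$ on $\hR^d$ and $g$ on $[0,T]\times\hR^d$ we write
$$[f]_q:=\sup_{z\in\hR^d}\|f\|_{L^q(\{|y-z|\le1\})},\qquad \|g\|_{p,q}:=\big\|\,t\mapsto[g(t,\cdot)]_q\big\|_{L^p(0,T)}.$$
Put $\ell:=|b|+|\sigma|^2$, where $|\sigma|$ is the Hilbert--Schmidt norm. Let $m:=2$, except that we may take $m:=1$ if $\sigma\equiv0$. The following {\it Standing Assumption} is in force in Sections 3--6.

\begin{assum}\label{A}
The functions $b:[0,T]\times\hR^d\to\hR^d$ and $\sigma:[0,T]\times\hR^d\to\hR^{d\times d'}$ are Borel. For some $p,q\in(1,\infty]$ we have $\|\ell\|_{p,q}<\infty$ and
$$\kappa:=1-\frac1p-\beta>0,\qquad\mbox{where}\quad \beta:=H\Big(m+\frac dq\Big).$$
\end{assum}

An infinite exponent can be replaced by a large finite one, so we assume $p,q<\infty$. The conjugate exponents are $p',q'$, and we note that $\beta p'<1$. Constants $C$ depend only on $d,H,T,p,q$ and an upper bound for $\|\ell\|_{p,q}$, and constants $C_n$ depend on $n$ as well. With $\cA$ the set of multi-indices $\alpha$ such that $1\le|\alpha|\le m$, we write
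$$b\cdot\nabla+\tfrac12{\rm tr}(\sigma\sigma^*\nabla^2)=\sum_{\alpha\in\cA}c_\alpha\partial^\alpha,\qquad |c_\alpha|\le\ell .$$

\begin{defn}\label{sol}
A solution on $[s,T]$ is a continuous $\hF$-adapted process $X=Y+B^H$ such that, almost surely, $\int_s^T\ell(r,X_r)dr<\infty$ and
$$Y_t=Y_s+\int_s^tb(r,X_r)dr+\int_s^t\sigma(r,X_r)dW_r,\qquad t\in[s,T].$$
A weak solution of (\ref{SDE}) is a set-up together with a solution on $[0,T]$ such that $X_0=x$. It is strong if $X$ is adapted to the augmented filtration of $(W,B)$.
\end{defn}

{\bf Freezing the Fractional Path.} Let $\hG=\{\cG_t\}$, where $\cG_t$ is generated by $\cF_t$ and the whole path of $B$. The increments of $W$ after time $t$ are independent of $\cG_t$. Hence $W$ is a $\hG$-Brownian motion, and $Y$ is an It\^o process in $\hG$ with the same decomposition. When we apply It\^o's formula to $Y$ in $\hG$, all functionals of $B$ are therefore constants. We shall alternate between the two filtrations, differentiating in $\hG$ and averaging in $\hF$.

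\medskip
{\bf Gaussian Weights.} The Wick product of jointly Gaussian centered variables $\zeta_1,\dots,\zeta_n$ is
$$\cW(\zeta_1,\dots,\zeta_n):=\partial_{\lambda_1}\cdots\partial_{\lambda_n}\Big|_{\lambda=0}\exp\Big\{\sum_j\lambda_j\zeta_j-\frac12{\rm Var}\Big(\sum_j\lambda_j\zeta_j\Big)\Big\},$$
and the empty product is $1$. It is a finite sum of products of covariances and variables in which each index occurs once. Consequently,
\begin{equation}\label{wick}
\|\cW(\zeta_1,\dots,\zeta_n)\|_{L^{q'}(\Omega)}\le C_n\prod_j\|\zeta_j\|_{L^2(\Omega)}.
\end{equation}
A {\it smooth cylinder function on $[v,T]$} is a functional $\Psi(\gamma)=\varphi(\gamma_{v_1},\dots,\gamma_{v_k})$ of a path $\gamma$, with $v_1,\dots,v_k\in[v,T]$ and $\varphi\in C_b^\infty$. For $y\in\hR^d$, the notation $y+\gamma$ stands for the translated path. The next lemma, proved in the Appendix, contains all that we need about $B^H$.

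\begin{lem}\label{gauss}
For $0\le u<v\le T$ there are Wiener integrals $\zeta^i_{u,v}=\int_u^T\eta_{u,v}dB^i$, $1\le i\le d$, continuous in $(u,v)$ with values in $L^2(\Omega)$, such that the following holds for every $\cF_u$-measurable random vector $y$.

\smallskip
{\rm(i)} $\|\zeta^i_{u,v}\|_{L^2(\Omega)}\le C(v-u)^{-H}$.

\smallskip
{\rm(ii)} Given $\cF_u$, the vector $B^H_v$ is Gaussian with a deterministic, non-degenerate covariance. For every Borel $f$,
$$\hE\big[|f(y+B^H_v)|^q\,\big|\,\cF_u\big]\le C(v-u)^{-Hd}[f]_q^q.$$

{\rm(iii)} If $\Psi$ is a smooth cylinder function on $[v,T]$, and $\zeta_1,\dots,\zeta_n$ are Wiener integrals with respect to $B$ over $[u,T]$, then
$$\hE\big[\partial_{y_i}\Psi(y+B^H)\,\cW(\zeta_1,\dots,\zeta_n)\,\big|\,\cF_u\big]=\hE\big[\Psi(y+B^H)\,\cW(\zeta^i_{u,v},\zeta_1,\dots,\zeta_n)\,\big|\,\cF_u\big].$$
\end{lem}

We fix versions of the $\zeta^i_{u,v}$ that are jointly measurable in $(u,v,\omega)$.

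\section{An Auxiliary Equation}

Let $\rho_\delta$, $\delta>0$, be a standard mollifier on $\hR^d$. With convolution in the space variable, define
$$b^\delta:=\rho_\delta*\big(b\1_{\{|b|\le1/\delta\}}\big),\qquad \sigma^\delta:=\rho_\delta*\big(\sigma\1_{\{|\sigma|\le1/\delta\}}\big).$$
These functions are bounded and Lipschitz in space, uniformly in time. Let $\ell^\delta$ and $c^\delta_\alpha$ be the associated quantities. Jensen's inequality gives $\ell^\delta\le\rho_\delta*\ell$. Therefore, for almost every $t$,
\begin{equation}\label{approx}
\begin{gathered}
[\ell^\delta(t,\cdot)]_q\le[\ell(t,\cdot)]_q,\\
\sigma^\delta(t,\cdot)\to\sigma(t,\cdot)\ \mbox{in }L^{2q}_{loc},\qquad c_\alpha^\delta(t,\cdot)\to c_\alpha(t,\cdot)\ \mbox{in }L^q_{loc},
\end{gathered}
\end{equation}
as $\delta\to0$. In particular, $(b^\delta,\sigma^\delta)$ satisfies Assumption \ref{A} with the same constants.

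We call (\ref{SDE}) with coefficients $(b^\delta,\sigma^\delta)$ the {\it auxiliary equation}. By It\^o's theory it has a unique solution on $[s,T]$, on any set-up and for any $\cF_s$-measurable $Y_s$. The solution starting from $x$ at time $0$ is denoted by $X^\delta$. Its law does not depend on the set-up.

The auxiliary equation is not Markovian, but it becomes so when the position is replaced by the curve $Y_s+B^H$ on $[s,T]$. For a deterministic $\gamma\in C([s,T];\hR^d)$, let $P^\delta_{s,\gamma}$ be the law of the solution of
\begin{equation}\label{frozen}
z_t=\gamma_t+\int_s^tb^\delta(r,z_r)dr+\int_s^t\sigma^\delta(r,z_r)dW_r,\qquad t\in[s,T].
\end{equation}

\begin{lem}\label{markov}
The map $\gamma\mapsto P^\delta_{s,\gamma}$ is a Borel kernel. If $\tilde X=\tilde Y+B^H$ solves the auxiliary equation on $[s,T]$, then its conditional law given $\cG_s$ is $P^\delta_{s,\gamma}$, evaluated at $\gamma=\tilde Y_s+B^H$.
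\end{lem}

{\it Proof.} By Gronwall's lemma, the solution of (\ref{frozen}) is Lipschitz in $\gamma$, in the mean square of the supremum norm. This gives the first claim. In the filtration $\hG$, the process $\tilde X$ solves (\ref{frozen}) with the $\cG_s$-measurable input $\tilde Y_s+B^H$, which is independent of the later increments of $W$. The second claim is clear for inputs with countably many values, and it follows in general by uniform approximation. \qed

The kernel is defined for {\it every} curve $\gamma$, and this is the only property of the auxiliary equation that the uniqueness proof needs. We shall never estimate a derivative of $P^\delta_{s,\gamma}$.

\section{The Krylov Estimate and Existence}

The following estimate holds for every solution in the sense of Definition \ref{sol}. No integrability in expectation is assumed beforehand.

\begin{lem}\label{krylov}
Let $X$ be a solution on $[s,T]$, let $t\in(s,T]$, and let $g\ge0$ be Borel. Then
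\begin{equation}\label{kry}
\hE\Big[\int_s^tg(r,X_r)dr\,\Big|\,\cF_s\Big]\le C(t-s)^{\kappa+mH}\|g\|_{p,q}.
\end{equation}
Moreover, for every integer $n\ge1$,
\begin{equation}\label{kryw}
\hE\int_s^tg(r,X_r)(t-r)^{(n-1)\kappa-mH}dr\le C_n(t-s)^{n\kappa}\|g\|_{p,q}.
\end{equation}
\end{lem}

{\it Proof.} Put $\tau=t-s$, and fix $A\in\cF_s$ and $M>0$. Define
$$\theta:=t\wedge\inf\Big\{r\ge s:\int_s^r\ell(u,X_u)du\ge M\Big\},\qquad\mu(g):=\hE\Big[\1_A\int_s^\theta g(r,X_r)dr\Big].$$
Thus $\mu(\ell)\le M$. Suppose first that $g\ge0$ is smooth with compact support. For fixed $r\in(s,t]$, It\^o's formula in $\hG$ gives
\begin{align*}
\hE\big[\1_Ag(r,Y_{r\wedge\theta}+B^H_r)\big]={}&\hE\big[\1_Ag(r,Y_s+B^H_r)\big]\\
&+\sum_{\alpha\in\cA}\int_s^r\hE\big[\1_{A\cap\{u<\theta\}}c_\alpha(u,X_u)\,\partial^\alpha g(r,Y_u+B^H_r)\big]du .
\end{align*}
The left side is at least $\hE[\1_{A\cap\{r<\theta\}}g(r,X_r)]$. By Lemma \ref{gauss}(ii), the first term on the right is at most $C\hP(A)(r-s)^{-Hd/q}[g(r,\cdot)]_q$. For the other terms we apply Lemma \ref{gauss}(iii) $|\alpha|$ times. H\"older's inequality, (\ref{wick}) and Lemma \ref{gauss}(i),(ii) then yield
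$$\big|\hE[\partial^\alpha g(r,Y_u+B^H_r)\,|\,\cF_u]\big|\le C(r-u)^{-\beta}[g(r,\cdot)]_q.$$
Integrating in $r$ and using H\"older's inequality in time, we obtain
\begin{equation}\label{pre}
\mu(g)\le C\|g\|_{p,q}\big(\tau^{\kappa+mH}\hP(A)+\tau^\kappa\mu(\ell)\big).
\end{equation}
Since $\|\cdot\|_{p,q}$ is dominated by the usual $L^p_tL^q_x$ norm, the finite measure $\mu$ does not charge Lebesgue null sets. Mollification extends (\ref{pre}) to bounded Borel $g\ge0$ with compact support, and monotone convergence extends it to all Borel $g\ge0$.

Now take $g=\ell$. If $\tau$ is so small that $C\|\ell\|_{p,q}\tau^\kappa\le1/2$, the finite number $\mu(\ell)$ can be absorbed on the left, and $\mu(\ell)\le C\tau^{\kappa+mH}\hP(A)$. We insert this into (\ref{pre}) and let $M\to\infty$. This proves (\ref{kry}) for short intervals. A bounded number of such intervals covers any $[s,t]$.

Finally, apply (\ref{kry}) on the intervals $[t-2^{-j}\tau,\,t-2^{-j-1}\tau]$, $j\ge0$. The left side of (\ref{kryw}) is then at most $C_n\|g\|_{p,q}\sum_j(2^{-j}\tau)^{n\kappa}$. \qed

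Existence now follows from Krylov's compactness argument (cf. \cite[Chapter 2]{Kr}).

\begin{prop}\label{exist}
For every $x\in\hR^d$, equation (\ref{SDE}) has a weak solution. The laws of $X^\delta$, $\delta>0$, are tight in $C([0,T];\hR^d)$.
\end{prop}

{\it Proof.} By (\ref{approx}), estimate (\ref{kry}) holds for $X^\delta$ uniformly in $\delta$. Writing a power of an integral as an integral over a simplex, and conditioning successively, we get
\begin{equation}\label{mom}
\hE\Big(\int_s^t\ell^\delta(r,X^\delta_r)dr\Big)^n\le n!\,C^n(t-s)^{n(\kappa+mH)},\qquad n\ge1 .
\end{equation}
The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give tightness.

By Skorokhod's theorem we may assume that, along a sequence $\delta\to0$, copies of $(X^\delta,W,B,B^H)$ converge uniformly, almost surely. We denote the limit by $(X,W,B,B^H)$. The joint law of the last three components is unchanged. Also $(W,B)$ is a Brownian motion in the augmented filtration $\hF$ of $(X,W,B)$, since independence of increments passes to the limit. The bound $\hE\int_0^Tg(r,X_r)dr\le C\|g\|_{p,q}$ holds for continuous $g\ge0$ with compact support. It extends to Borel $g\ge0$ as in the preceding proof. In particular, $\int_0^T\ell(r,X_r)dr<\infty$ almost surely.

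Let $f$ be one of $b$, $\sigma$, $\sigma\sigma^*$, and let $f^\delta$ be its auxiliary counterpart. We claim that
\begin{equation}\label{limit}
\int_0^tf^\delta(r,X^\delta_r)dr\to\int_0^tf(r,X_r)dr\qquad\mbox{in probability.}
\end{equation}
Indeed, fix $R>0$ and a bounded continuous function $\bar f$, and let $\chi$ be the indicator of the ball of radius $R$. If both paths stay in this ball, the difference in (\ref{limit}) is at most
$$\int_0^T\Big\{(\chi|f^\delta-\bar f|)(r,X^\delta_r)+|\bar f(r,X^\delta_r)-\bar f(r,X_r)|+(\chi|\bar f-f|)(r,X_r)\Big\}dr.$$
By the Krylov estimates, (\ref{approx}) and dominated convergence, the upper limit of the expectation of this expression is at most $C\|\chi(f-\bar f)\|_{p,q}$. This can be made arbitrarily small by the choice of $\bar f$. Letting $R\to\infty$ proves the claim.

Put $M_t:=X_t-x-B^H_t-\int_0^tb(r,X_r)dr$. By (\ref{limit}) and the uniform integrability supplied by (\ref{mom}), the processes
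$$M_t,\qquad M_tM_t^*-\int_0^t\sigma\sigma^*(r,X_r)dr,\qquad M_tW_t^*-\int_0^t\sigma(r,X_r)dr$$
are $\hF$-martingales. Hence $M-\int_0^\cdot\sigma(r,X_r)dW_r$ has zero quadratic variation, and $X$ solves (\ref{SDE}). \qed

\section{A Local Expansion}

Throughout this section we fix $s<t\le T$ and a solution $X=Y+B^H$ on $[s,T]$. We also fix an $\cF_s$-measurable random variable $\xi$ with $|\xi|\le1$, and a Borel function $F$ on $C([t,T];\hR^d)$ with $|F|\le1$. Our aim is to compute $\hE[\xi F(Y_t+B^H)]$, up to a small error, from $Y_s$ and the coefficients alone. It is essential that $F$ sees the path only from time $t$ on. In return, no regularity of $F$ is needed.

For $n\ge1$ let $\Delta_n:=\{r=(r_1,\dots,r_n):s<r_1<\dots<r_n<t\}$, and put $r_{n+1}:=t$. Let $\ba=(\alpha_1,\dots,\alpha_n)\in\cA^n$. We denote by $\cW_{\ba}(r)$ the Wick product of the variables $\zeta^i_{r_j,r_{j+1}}$, $1\le i\le d$, $1\le j\le n$, each repeated as many times as the $i$-th entry of $\alpha_j$. It is independent of $\cF_{r_1}$. By (\ref{wick}) and Lemma \ref{gauss}(i),
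\begin{equation}\label{Wbound}
\|\cW_{\ba}(r)\|_{L^{q'}(\Omega)}\le C_n\prod_{j=1}^n(r_{j+1}-r_j)^{-mH}.
\end{equation}
For Borel functions $f=(f_1,\dots,f_n)$ on $[0,T]\times\hR^d$, define
\begin{gather*}
Z(r;y):=F(y+B^H)\,\cW_{\ba}(r)\prod_{j=1}^nf_j(r_j,y+B^H_{r_j}),\\
S_{\ba}(f):=\int_{\Delta_n}\hE[\xi Z(r;Y_s)]dr,\qquad R_{\ba}(f):=\int_{\Delta_n}\hE[\xi Z(r;Y_{r_1})]dr .
\end{gather*}
For $n=0$ we put $S_\emptyset:=\hE[\xi F(Y_s+B^H)]$ and $R_\emptyset:=\hE[\xi F(Y_t+B^H)]$. The terms $S_{\ba}$ involve the solution only through $Y_s$.

\begin{lem}\label{bounds}
For $n\ge1$,
$$\int_{\Delta_n}\hE\big[|Z(r;Y_s)|+|Z(r;Y_{r_1})|\big]dr\le C_n(t-s)^{n\kappa}\prod_{j=1}^n\|f_j\|_{p,q}.$$
\end{lem}

{\it Proof.} We separate $\cW_{\ba}(r)$ from the other factors by H\"older's inequality, and apply Lemma \ref{gauss}(ii) successively at the times $r_n,\dots,r_1$. With $r_0:=s$, this gives
\begin{equation}\label{Sint}
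\hE\big[|Z(r;Y_s)|\,\big|\,\cF_s\big]\le C_n\prod_{j=1}^n[f_j(r_j,\cdot)]_q\,(r_j-r_{j-1})^{-Hd/q}(r_{j+1}-r_j)^{-mH}.
\end{equation}
Each gap appears with an exponent at least $-\beta$, and the exponents add up to $-n\beta$. Since $\beta p'<1$, H\"older's inequality on $\Delta_n$ leads to a convergent Dirichlet integral. The resulting power of $t-s$ is $n/p'-n\beta=n\kappa$.

For the second term we condition on $\cF_{r_1}$ instead, and recall that $Y_{r_1}+B^H_{r_1}=X_{r_1}$:
$$\hE\big[|Z(r;Y_{r_1})|\,\big|\,\cF_{r_1}\big]\le C_n|f_1(r_1,X_{r_1})|\,(t-r_n)^{-mH}\prod_{j=2}^n[f_j(r_j,\cdot)]_q(r_j-r_{j-1})^{-\beta}.$$
Integration in $r_2,\dots,r_n$, as before, gives the bound
$$C_n|f_1(r_1,X_{r_1})|\,(t-r_1)^{(n-1)\kappa-mH}\prod_{j=2}^n\|f_j\|_{p,q}.$$
It remains to apply (\ref{kryw}). \qed

\begin{lem}\label{step}
Let $n\ge0$ and $\ba\in\cA^n$, and assume that $\|f_j\|_{p,q}<\infty$ for all $j$. Then
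\begin{equation}\label{rec}
R_{\ba}(f)=S_{\ba}(f)+\sum_{\alpha_0\in\cA}R_{(\alpha_0,\ba)}(c_{\alpha_0},f).
\end{equation}
\end{lem}

{\it Proof.} Suppose first that $F$ is a smooth cylinder function and that $f_j\in C_b^\infty$. Fix $r\in\Delta_n$; when $n=0$, read $r_1=t$. Then $Z(r;y)=\Psi(y+B^H)\cW_{\ba}(r)$, where $\Psi$ is a smooth cylinder function on $[r_1,T]$. We apply It\^o's formula in $\hG$ to $Z(r;Y_u)$, $u\in[s,r_1]$. The stochastic integral has mean zero, because $\nabla_y\Psi$ is bounded, $\cW_{\ba}(r)$ is square integrable, and $\hE\int_s^t\ell(u,X_u)du<\infty$. Hence
\begin{align*}
\hE[\xi Z(r;Y_{r_1})]={}&\hE[\xi Z(r;Y_s)]\\
&+\sum_{\alpha_0\in\cA}\int_s^{r_1}\hE\big[\xi\,c_{\alpha_0}(u,X_u)\,\partial_y^{\alpha_0}\Psi(Y_u+B^H)\,\cW_{\ba}(r)\big]du .
\end{align*}
Now condition on $\cF_u$ and apply Lemma \ref{gauss}(iii) $|\alpha_0|$ times, with $v=r_1$. The last expectation becomes
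$$\hE\big[\xi\,c_{\alpha_0}(u,Y_u+B^H_u)\,\Psi(Y_u+B^H)\,\cW_{(\alpha_0,\ba)}(u,r)\big].$$
This is the integrand of $R_{(\alpha_0,\ba)}(c_{\alpha_0},f)$ at the point $(u,r)\in\Delta_{n+1}$. Integrating in $r$ gives (\ref{rec}), and Lemma \ref{bounds} justifies the use of Fubini's theorem.

No derivative appears in (\ref{rec}). By Lemma \ref{bounds} with $F=f_1=\dots=f_n=1$, each of its terms is continuous under bounded pointwise convergence of any one of $F,f_1,\dots,f_n$. The monotone class theorem therefore extends (\ref{rec}) to bounded Borel data. For unbounded $f_j$ we truncate, and use Lemma \ref{bounds} and dominated convergence. \qed

Write $c_{\ba}:=(c_{\alpha_1},\dots,c_{\alpha_n})$. Starting from $R_\emptyset$, we apply Lemma \ref{step} $N$ times and bound the remaining terms by Lemma \ref{bounds}. This proves the main result of the section.

\begin{prop}\label{expansion}
For every $N\ge1$,
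$$\Big|\hE[\xi F(Y_t+B^H)]-\sum_{n=0}^{N-1}\sum_{\ba\in\cA^n}S_{\ba}(c_{\ba})\Big|\le C_N(t-s)^{N\kappa}.$$
The constant does not depend on $\xi$, $F$ or the solution. \qed
\end{prop}

\section{Weak Well-posedness}

We first compare an arbitrary solution with the auxiliary equation on a single interval.

\begin{lem}\label{block}
Let $X=Y+B^H$ be a solution on $[s,T]$. On the same set-up, let $\tilde Y^\delta+B^H$ solve the auxiliary equation on $[s,T]$ with $\tilde Y^\delta_s=Y_s$. Then, for $t\in(s,T]$ and $N\ge1$,
$$\limsup_{\delta\to0}\ \sup_{\xi,F}\big|\hE\big[\xi\{F(Y_t+B^H)-F(\tilde Y^\delta_t+B^H)\}\big]\big|\le C_N(t-s)^{N\kappa},$$
where the supremum is over all $\xi$ and $F$ as in Section 5.
\end{lem}

{\it Proof.} Proposition \ref{expansion} applies to both processes, with the same constant and the same initial value $Y_s$. The terms with $n=0$ agree. It suffices to show that $S_{\ba}(c^\delta_{\ba})-S_{\ba}(c_{\ba})\to0$, uniformly in $\xi$ and $F$, for each $\ba\in\cA^n$ with $n\ge1$. By H\"older's inequality this difference is bounded by
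\begin{equation}\label{diff}
\int_{\Delta_n}\|\cW_{\ba}(r)\|_{L^{q'}(\Omega)}\,\hE\Big[\hE\big[|\Pi^\delta(r)-\Pi(r)|^q\,\big|\,\cF_s\big]^{1/q}\Big]dr,
\end{equation}
where $\Pi(r):=\prod_jc_{\alpha_j}(r_j,Y_s+B^H_{r_j})$, and $\Pi^\delta(r)$ is defined likewise. Neither $\xi$ nor $F$ occurs in (\ref{diff}).

By Lemma \ref{gauss}(ii), the vector $(Y_s+B^H_{r_j})_{j\le n}$ has a Gaussian density on $\hR^{nd}$, given $\cF_s$. By (\ref{approx}), for almost every $r$ the functions $\prod_jc^\delta_{\alpha_j}(r_j,z_j)$ converge to $\prod_jc_{\alpha_j}(r_j,z_j)$ in $L^q_{loc}(\hR^{nd})$. Their $L^q$ norms on unit cubes are uniformly bounded. Hence the conditional expectation in (\ref{diff}) tends to zero almost surely. The right side of (\ref{Sint}) with $f_j=\ell$ is a deterministic integrable majorant, up to a constant. Thus (\ref{diff}) tends to zero. \qed

We can now prove the main theorem.

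\begin{thm}\label{main}
Under Assumption \ref{A}, equation (\ref{SDE}) has a weak solution for every $x\in\hR^d$, and the joint law of $(X,W,B^H)$ is unique. Moreover, $X^\delta$ converges to $X$ in law as $\delta\to0$. In particular, these conclusions hold for all bounded Borel $b$ and $\sigma$ if $H<1/2$.
\end{thm}

{\it Proof.} Existence is Proposition \ref{exist}. Let $X=Y+B^H$ be any weak solution.

\smallskip
{\it Step 1: the law of $X$.} Fix finitely many times in $[0,T]$, and attach to each of them a Borel function bounded by $1$. Choose $N$ with $N\kappa>1$. Let $0=s_0<\dots<s_J=T$ be a partition of mesh at most $\tau$ that contains the given times. Let $\varphi_j$ be the function attached to $s_j$, with $\varphi_j:=1$ at the added points. The functional
$$\Phi(z):=\prod_{j=0}^J\varphi_j(z_{s_j})$$
does not depend on the partition. Define
$$\xi_j:=\prod_{l\le j}\varphi_l(X_{s_l}),\qquad F^\delta_j(\gamma):=\int\prod_{l\ge j}\varphi_l(z_{s_l})\,P^\delta_{s_j,\gamma}(dz).$$
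By Lemma \ref{markov}, $F^\delta_j$ is a Borel function on $C([s_j,T];\hR^d)$, bounded by $1$.

Let $X^{j}=Y^{j}+B^H$ be the process that equals $X$ on $[0,s_j]$ and solves the auxiliary equation on $[s_j,T]$. Then $X^0=X^\delta$ and $X^J=X$. Both $X^j$ and $X^{j+1}$ agree with $X$ up to time $s_j$, and both solve the auxiliary equation after time $s_{j+1}$. Conditioning on $\cG_{s_{j+1}}$ and using Lemma \ref{markov}, we find
$$\hE\Phi(X^{j+1})-\hE\Phi(X^j)=\hE\Big[\xi_j\big\{F^\delta_{j+1}(Y_{s_{j+1}}+B^H)-F^\delta_{j+1}(Y^j_{s_{j+1}}+B^H)\big\}\Big].$$
Lemma \ref{block} is uniform in $F$, so it applies although $F^\delta_{j+1}$ depends on $\delta$. Summing over $j$ gives
$$\limsup_{\delta\to0}\big|\hE\Phi(X)-\hE\Phi(X^\delta)\big|\le C_N\sum_{j<J}(s_{j+1}-s_j)^{N\kappa}\le C_NT\tau^{N\kappa-1}.$$
The left side does not depend on $\tau$, so it vanishes. Thus the finite-dimensional distributions of $X$ are the limits of those of $X^\delta$, and they are the same for all weak solutions. Together with tightness, this also proves that $X^\delta\to X$ in law.

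\smallskip
{\it Step 2: the joint law.} Let $\lambda$ and $\eta$ be deterministic step functions with values in $\hR^{d'}$ and $\hR^d$. Put
$$\mathcal{E}:=\exp\Big\{\int_0^T\lambda\cdot dW+\int_0^T\eta\cdot dB-\frac12\int_0^T(|\lambda|^2+|\eta|^2)dr\Big\},$$
and $h_t:=\int_0^tK_H(t,r)\eta_rdr$. By Girsanov's theorem, under the measure $\mathcal{E}\,d\hP$ the process $X-h$ is a weak solution of (\ref{SDE}) with coefficients
$$(b+\sigma\lambda)(t,\,\cdot+h_t)\qquad\mbox{and}\qquad\sigma(t,\,\cdot+h_t).$$
These satisfy Assumption \ref{A}. By Step 1, $\hE[\mathcal{E}\,\Phi(X)]$ is the same for all weak solutions. As $\lambda$, $\eta$ and $\Phi$ vary, these numbers determine the law of $(X,W,B)$. \qed

\begin{rem}{\rm
(a) Conditioning on $B$ gives, for almost every path of $B^H$, a weak solution of the equation with that path as a deterministic input. This is the type of solution considered in \cite{BH}. Theorem \ref{main} identifies these conditional laws among all solutions that do not anticipate $B^H$, as is customary for weak solutions. It does not exclude further solutions that use the future of the frozen path.

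(b) If $\sigma\equiv0$, we may take $m=1$. The theorem then gives existence and uniqueness in law for every $H\in(0,1)$, provided $1/p+H(1+d/q)<1$. We include this case because the proof is the same, and we claim no priority for it; see \cite{BG,BMy,BLM}. \qed}
\end{rem}

\section{Verification of the Sharpness}

In this section $d\ge2$, $T=1$, $x=0$ and $b=0$. Let $t_n:=2^{-n}$ and $J_n:=(t_{n+1},t_n]$ for $n\ge0$. Put $i(n):=1$ for odd $n$ and $i(n):=2$ for even $n$, and let $e_1,e_2$ be the first two coordinate vectors. Fix a smooth function $\psi:\hR\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

The first example is a variant of Girsanov's example \cite{Gi} in which the noise is too weak to leave the region where $\sigma$ vanishes.

\begin{thm}\label{super}
Let $H\in(0,1)$ and $p,q\in(1,\infty]$ satisfy $1/p+H(2+d/q)>1$. Then there is a Borel $\sigma$ with $\||\sigma|^2\|_{p,q}<\infty$ for which (\ref{SDE}) has two strong solutions with different laws. In particular, this happens with a bounded $\sigma$ for every $H>1/2$.
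\end{thm}

{\it Proof.} Choose $0<\gamma_1<\gamma_2<\gamma_3<H$ such that $1/p+\gamma_1(2+d/q)>1$. Take $d'=1$, and for $t\in J_n$ define
\begin{gather*}
\sigma(t,y):=t^{\gamma_2-1/2}\chi(t,y)\,e_{i(n)},\\
\chi(t,y):=\psi(|y|t^{-\gamma_3}-1)\big(1-\psi(|y|t^{-\gamma_1}-1)\big).
\end{gather*}
Thus $\chi=0$ if $|y|\le t^{\gamma_3}$ or $|y|\ge2t^{\gamma_1}$, and $\chi=1$ if $2t^{\gamma_3}\le|y|\le t^{\gamma_1}$. We have $[|\sigma(t,\cdot)|^2]_q\le Ct^{2\gamma_2-1+\gamma_1d/q}$. The exponent is larger than $-1/p$, so $\||\sigma|^2\|_{p,q}<\infty$.

Let $M$ be the Gaussian martingale with $M_0=0$ and $dM_t=t^{\gamma_2-1/2}e_{i(n)}dW_t$ on $J_n$. We claim that, almost surely, for all sufficiently small $t>0$,
\begin{equation}\label{small}
|B^H_t|\le t^{\gamma_3},\qquad 3t^{\gamma_3}\le|M_t|\le\tfrac12t^{\gamma_1}.
\end{equation}
The first bound follows from the H\"older continuity of $B^H$. By Doob's inequality, the upper bound on $M$ fails somewhere in $J_n$ with probability at most $Ct_n^{2(\gamma_2-\gamma_1)}$. The coordinate $M^{i(n+1)}$ is constant on $J_n$, and its value is Gaussian with variance at least $ct_n^{2\gamma_2}$. Hence the lower bound fails somewhere in $J_n$ with probability at most $Ct_n^{\gamma_3-\gamma_2}$. The Borel--Cantelli lemma gives (\ref{small}).

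It follows that $\chi(t,B^H_t)=0$ and $\chi(t,M_t+B^H_t)=1$ for all small $t>0$. Therefore each of $B^H$ and $M+B^H$ solves (\ref{SDE}) up to a strictly positive stopping time. On every interval $[\varepsilon,1]$ the function $\sigma$ is bounded and Lipschitz in $y$, so both processes extend to strong solutions on $[0,1]$. Almost surely, for small $t$, the first satisfies $|X_t|\le t^{\gamma_3}$ and the second satisfies $|X_t|\ge2t^{\gamma_3}$. Their laws are different. \qed

\begin{rem}{\rm
For bounded coefficients and $d\ge3$, uniqueness also fails at $H=1/2$. By \cite{Na} there is a bounded, Borel, uniformly elliptic matrix function $a$ whose martingale problem has more than one solution. After rescaling, we may assume that $a\ge I$ and that the solutions differ on $[0,1]$. Each of them is the law of a weak solution of (\ref{SDE}) with $\sigma=(a-I)^{1/2}$. Thus, for $d\ge3$, all bounded Borel coefficients give uniqueness in law if and only if $H<1/2$. We leave open the remaining cases of equality in (\ref{sub}), and the supercritical range for $d=1$. \qed}
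\end{rem}

The second example is modeled on Tsirelson's equation \cite{Ts}. It shows that Theorem \ref{main} cannot be improved to a statement about strong solutions.

\begin{thm}\label{nostrong}
There is a bounded Borel $\sigma$ such that (\ref{SDE}) has no strong solution, for any $H\in(0,1)$.
\end{thm}

{\it Proof.} There is a constant $C_0\ge1$ such that
\begin{equation}\label{sine}
\hP\{|\sin(G/2)|<\varepsilon\}\le C_0\varepsilon,\qquad\varepsilon>0,
\end{equation}
for every Gaussian variable $G$ of variance at least $1$. Put $\varepsilon_n:=2^{-n}/(4C_0)$ and $k_n:=\varepsilon_{n+1}^{-1}|J_{n+1}|^{-1/2}$. Take $d'=2$, and define $\sigma$ on $J_n$ by
$$\sigma(t,y)\,dW_t:=e_{i(n)}\big\{\cos(k_ny^{i(n+1)})\,dW^1_t+\sin(k_ny^{i(n+1)})\,dW^2_t\big\}.$$

Suppose that $X$ is a strong solution, so that it is a non-anticipating functional of $(W,B)$. Let $W^N$ be obtained from $W$ by replacing its increments on $[0,t_N]$ with those of an independent Brownian motion. Let $X^N$ be the same functional of $(W^N,B)$, and let $\hF$ be generated by all these processes. The $\sigma$-fields generated by $B$ and the increments of $W$ after $t_N$ increase to the one generated by $(W,B)$. Hence
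\begin{equation}\label{conv}
X^N_{t_1}-X_{t_1}\to0\quad\mbox{in probability, as }N\to\infty.
\end{equation}

Fix $N\ge1$ and put $D:=X-X^N$. The fractional noise cancels in $D$, and the coordinate $D^{i(n+1)}$ is constant on $J_n$. The coordinate $D^{i(n)}$ is a martingale on $J_n$, and its quadratic variation grows at the rate
$$4\sin^2\big(k_nD^{i(n+1)}_{t_{n+1}}/2\big)\quad\mbox{if }n<N,\qquad\quad 2\quad\mbox{if }n=N.$$
This rate is $\cF_{t_{n+1}}$-measurable, so $D^{i(n)}_{t_n}$ is Gaussian given $\cF_{t_{n+1}}$. Let $A_N:=\Omega$, and for $n<N$ let
$$A_n:=\big\{|\sin(k_nD^{i(n+1)}_{t_{n+1}}/2)|\ge\varepsilon_n\big\}\in\cF_{t_{n+1}}.$$
On $A_{n+1}$, the conditional variance of $k_nD^{i(n+1)}_{t_{n+1}}$ given $\cF_{t_{n+2}}$ is at least $k_n^2\varepsilon_{n+1}^2|J_{n+1}|=1$. By (\ref{sine}),
$$\hP(A_n^c)\le\hP(A_{n+1}^c)+C_0\varepsilon_n.$$
Summing over $n<N$ gives $\hP(A_0)\ge1/2$. On $A_0$ we have $|D_{t_1}|\ge2\varepsilon_0/k_0$. Neither bound depends on $N$, which contradicts (\ref{conv}). \qed

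\section{Appendix}

[{\it Proof of Lemma \ref{gauss}.}] Let $\psi$ be as in Section 7, and put $h(t):=\psi((t-u)/(v-u))$. Thus $h=0$ up to time $u$, and $h=1$ from time $v$ on.

\smallskip
(i) A scalar fractional Brownian motion $\bar B$ on the whole line has the spectral representation
$$\bar B_t=c_H\int_{\hR}\frac{e^{it\omega}-1}{i\omega}\,|\omega|^{1/2-H}\,\mathcal{N}(d\omega),$$
where $\mathcal{N}$ is a Hermitian complex white noise. Let $\phi(\omega):=\int e^{it\omega}h'(t)dt$, and put
$$\bar\zeta:=\frac1{2\pi c_H}\int_\hR\phi(\omega)|\omega|^{H-1/2}\,\mathcal{N}(d\omega).$$
Plancherel's identity and a change of variables give
$$\hE[\bar\zeta\bar B_t]=\int_0^th'(r)dr=h(t),\qquad \hE\bar\zeta^2=C\int_\hR|\phi(\omega)|^2|\omega|^{2H-1}d\omega=C'(v-u)^{-2H}.$$
Also, $\bar\zeta$ depends continuously on $(u,v)$ in $L^2$. Project $\bar\zeta$ onto the Gaussian space spanned by $\{\bar B_t\}_{t\in[0,T]}$. In the canonical representation, the projection is the Wiener integral of a function $\eta_{u,v}\in L^2(0,T)$ such that
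\begin{equation}\label{ramp}
\int_0^tK_H(t,r)\eta_{u,v}(r)dr=h(t),\quad t\in[0,T],\qquad \|\eta_{u,v}\|_{L^2}\le C(v-u)^{-H}.
\end{equation}
The projection is orthogonal to $\bar B_t$ for $t\in[0,u]$. These variables span the same space as the underlying Brownian motion up to time $u$. Therefore $\eta_{u,v}=0$ almost everywhere on $[0,u]$, and (i) follows.

\smallskip
(ii) Given $\cF_u$, the vector $B^H_v$ is Gaussian with covariance $\vartheta I$, where
$$\vartheta=\int_u^vK_H(v,r)^2dr\le T^{2H}.$$
Take $t=v$ in (\ref{ramp}). The Cauchy--Schwarz inequality gives $1\le C\vartheta^{1/2}(v-u)^{-H}$, so $\vartheta\ge c(v-u)^{2H}$. The suprema of the Gaussian density over the unit cubes of a lattice have a sum at most $C\vartheta^{-d/2}$. This proves (ii).

\smallskip
(iii) Put $\zeta_0:=\zeta^i_{u,v}$, and let $h_j(t):=\hE[\zeta_jB^H_t]$ for $0\le j\le n$. By (\ref{ramp}), $h_0=he_i$, where $e_i$ is the $i$-th coordinate vector. The Cameron--Martin formula, applied to the increments of $B$ after time $u$, gives
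\begin{align*}
\hE\Big[\Psi(y+B^H)\exp\Big\{\sum_{j=0}^n\lambda_j\zeta_j-\frac12{\rm Var}\Big(\sum_{j=0}^n\lambda_j\zeta_j\Big)\Big\}\,\Big|\,\cF_u\Big]\\
=\hE\Big[\Psi\Big(y+B^H+\sum_{j=0}^n\lambda_jh_j\Big)\,\Big|\,\cF_u\Big].
\end{align*}
Since $h=1$ on $[v,T]$, the right side does not change if $\lambda_0h_0$ is replaced by the constant vector $\lambda_0e_i$. Hence its derivative in $\lambda_0$ at $\lambda_0=0$ is
$$\hE\Big[\partial_{y_i}\Psi\Big(y+B^H+\sum_{j=1}^n\lambda_jh_j\Big)\,\Big|\,\cF_u\Big].$$
Apply the Cameron--Martin formula to this expression, and differentiate once in each of $\lambda_1,\dots,\lambda_n$ at zero. This gives (iii). \qed

\begin{thebibliography}{99}

\bibitem{BM} Bai, L. and Ma, J., {\it On optimal dividend and investment strategy under renewal risk models}, arXiv preprint, August 2019.

\bibitem{BNP} Ba\~nos, D., Nilssen, T. and Proske, F., {\it Strong existence and higher order Fr\'echet differentiability of stochastic flows of fractional Brownian motion driven SDEs with singular drift}, J. Dynam. Differential Equations {\bf 32} (2020), 1819--1866.

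\bibitem{BH} Bechtold, F. and Hofmanov\'a, M., {\it Weak solutions for singular multiplicative SDEs via regularization by noise}, Stochastic Process. Appl. {\bf 157} (2023), 413--435.

\bibitem{BG} Butkovsky, O. and Gallay, S., {\it Weak existence for SDEs with singular drifts and fractional Brownian or L\'evy noises beyond the subcritical regime}, arXiv preprint, 2023.

\bibitem{BLM} Butkovsky, O., L\^e, K. and Matsuda, T., {\it Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts}, arXiv:2611.16344.

\bibitem{BMy} Butkovsky, O. and Mytnik, L., {\it Weak uniqueness for singular stochastic equations}, arXiv preprint, 2024.

\bibitem{CG} Catellier, R. and Gubinelli, M., {\it Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. {\bf 126} (2016), 2323--2366.

\bibitem{Da} Davie, A. M., {\it Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007), Art. ID rnm124.

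\bibitem{DU} Decreusefond, L. and \"Ust\"unel, A. S., {\it Stochastic analysis of the fractional Brownian motion}, Potential Anal. {\bf 10} (1999), 177--214.

\bibitem{GG} Galeati, L. and Gerencs\'er, M., {\it Solution theory of fractional SDEs in complete subcritical regimes}, Forum Math. Sigma {\bf 13} (2025).

\bibitem{GH} Galeati, L. and Harang, F. A., {\it Regularization of multiplicative SDEs through additive noise}, Ann. Appl. Probab. {\bf 32} (2022), 3930--3963.

\bibitem{Gi} Girsanov, I. V., {\it An example of non-uniqueness of the solution of the stochastic equation of K. It\^o}, Theory Probab. Appl. {\bf 7} (1962), 325--331.

\bibitem{HR} Hess-Childs, E. and Rowan, K., {\it Sharp pathwise nonuniqueness for additive SDEs}, arXiv:2604.23883.

\bibitem{Kr} Krylov, N. V., {\it Controlled Diffusion Processes}, Springer, 1980.

\bibitem{Na} Nadirashvili, N., {\it Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 24} (1997), 537--549.

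\bibitem{NO} Nualart, D. and Ouknine, Y., {\it Regularization of differential equations by fractional noise}, Stochastic Process. Appl. {\bf 102} (2002), 103--116.

\bibitem{SV} Stroock, D. W. and Varadhan, S. R. S., {\it Multidimensional Diffusion Processes}, Springer, 1979.

\bibitem{Ts} Tsirelson, B. S., {\it An example of a stochastic differential equation having no strong solution}, Theory Probab. Appl. {\bf 20} (1975), 416--418.

\bibitem{VZ} Viens, F. and Zhang, J., {\it A martingale approach for fractional Brownian motions and related path dependent PDEs}, Ann. Appl. Probab. {\bf 29} (2019), 3489--3540.

\end{thebibliography}
\end{document}
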